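\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\D{\mathbb{D}}
\def\q{\mathfrak{q}}
\def\Ham{\mathcal{H}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\im}{Im}
\let\phi=\varphi
\let\epsilon=\varepsilon

\title[A uniqueness theorem for magnetic ground states]
{A uniqueness theorem for magnetic ground states in simply connected domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Perron--Frobenius theorem for the operator
\[
(-i\nabla-A)^2+V
\]
in a bounded simply connected planar domain: if the lowest eigenvalue exceeds
$\sup(V+|\curl A|)$, then it is simple and the ground state has no zeros. With
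the Dirichlet condition this covers every constant field $b$, and the Pauli
operator with every non-negative field. It follows that strong diamagnetism
holds at all field strengths in every such domain, in the form
$0<\lambda'(b)<b/\lambda(b)$. We also show that a positive magnetic well in the
whole plane obeys strong diamagnetism for large fields, a question raised by
Fournais and Persson Sundqvist.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Definition of $\Ham$ and main result}
Let $\Omega\subset\R^2$ be a bounded, simply connected domain. For a smooth real
vector field $A$ and a smooth real function $V$ on $\R^2$ we consider
\[
\Ham=(-i\nabla-A)^2+V,\qquad \beta=\curl A=\partial_1A_2-\partial_2A_1,
\]
in $L^2(\Omega)$. The boundary condition is either the Dirichlet condition, for
which no regularity of $\partial\Omega$ is required, or the Robin condition
\begin{equation}\label{eq:robin}
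\nu\cdot(\nabla-iA)u+\gamma u=0\quad\text{on }\partial\Omega.
\end{equation}
In the second case $\partial\Omega$ and $\gamma\colon\partial\Omega\to\R$ are
smooth, and $\nu$ is the outward normal. We write $\lambda$ for the lowest
eigenvalue of $\Ham$, and $\nabla^\perp=(-\partial_2,\partial_1)$.

Without a magnetic field the ground state is unique and positive. With a field
neither property is guaranteed, and uniqueness is a delicate matter even for
model operators. For the field $\beta=x_1^k$ in the plane it amounts to the
uniqueness of the $\alpha$ that minimizes the lowest eigenvalue of
\[
-\frac{d^2}{dt^2}+\Bigl(\frac{t^{k+1}}{k+1}-\alpha\Bigr)^2 .
\]
This was proved in~\cite{helf,hepe} for odd $k$, and by Fournais and Persson
Sundqvist~\cite{fope1} for even $k$. The latter authors used the case $k=2$
in~\cite{fope2} to treat a field vanishing on a circle. There the ground state
changes its angular momentum infinitely often as the field grows, and the
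energy is not eventually increasing in the field strength. In other words,
\emph{strong diamagnetism} fails. Such oscillations are the spectral
counterpart of the Little--Parks effect in superconductivity.

Our main result is a criterion that excludes level crossings. It needs no
symmetry and no asymptotic regime.

\begin{thm}\label{thm:main}
Assume that
\begin{equation}\label{eq:hyp}
\lambda>\sup_\Omega\bigl(V+|\beta|\bigr).
\end{equation}
Then $\lambda$ is simple, and the ground state $u$ has no zero in $\Omega$.
Moreover, there is a smooth real function $\theta$ on $\Omega$ such that
\begin{equation}\label{eq:theta}
\im\bigl(\bar u(\nabla-iA)u\bigr)=\tfrac12\nabla^\perp\bigl(\theta|u|^2\bigr),
\qquad
|\theta|\leq\kappa:=\sup_\Omega\frac{|\beta|}{\lambda-V}<1,
\end{equation}
and $\theta\geq0$ if $\beta\geq0$.
\end{thm}

\begin{remark}
The theorem is sharp in two respects. It is false for an annulus, and it
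becomes false if any $\epsilon>0$ is subtracted from the right-hand side
of~\eqref{eq:hyp}; see Remark~\ref{rem:sharp}. Examples of this kind go back at
least to Lavine and O'Carroll~\cite{laoc}. For $\beta=0$ in domains with holes,
multiplicity and zeros of ground states were studied in~\cite{hhoo}.
\end{remark}

\subsection{Consequences for dia- and paramagnetism}
With the Dirichlet condition, \eqref{eq:hyp} is automatic in two basic cases.
The first is a constant field. Let $\lambda(\beta)$ denote the lowest Dirichlet
eigenvalue of $(-i\nabla-A)^2$ in $\Omega$; it depends on $A$ only through
$\beta$.

\begin{thm}\label{thm:const}
Let $\Omega$ be any bounded, simply connected domain and let $b>0$ be a
constant.
\begin{enumerate}
\item The eigenvalue $\lambda(b)$ is simple, and its eigenfunction has no zero
in $\Omega$. The function $b\mapsto\lambda(b)$ is real analytic, and
\begin{equation}\label{eq:deriv}
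0<\lambda'(b)<\frac{b}{\lambda(b)}.
\end{equation}
In particular it is strictly increasing on $[0,+\infty)$, and
$\lambda(b)<\sqrt{\lambda(0)^2+b^2}$.
\item If $\beta\geq b$ in $\Omega$, then $\lambda(\beta)\geq\lambda(b)$. If
$|\beta|\leq b$ in $\Omega$, then $\lambda(\beta)\leq\lambda(b)$.
\end{enumerate}
\end{thm}

The second case is the Pauli operator. Let $\lambda_P(\beta)$ be the lowest
Dirichlet eigenvalue of $(-i\nabla-A)^2-\beta$. Here the field may vary, and it
may vanish along curves.

\begin{thm}\label{thm:pauli}
Let $\Omega$ be any bounded, simply connected domain and let $\beta\geq0$ in
$\Omega$. Then $\lambda_P(\beta)$ is simple, and its eigenfunction has no zero
in $\Omega$. If $\tilde\beta\leq\beta$ and $\tilde\beta\not\equiv\beta$ in
$\Omega$, then $\lambda_P(\tilde\beta)>\lambda_P(\beta)$.
\end{thm}

\begin{remark}
For the disc with a constant field the ground state is known to be radial
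(see~\cite{er1}). In general domains, the simplicity results we are aware of are
asymptotic. Weak fields are covered by perturbation theory. Strong positive
fields, studied in~\cite{ekp,hepe2,bltrs}, are covered by~\cite{bltrs} if
$\Omega$ is smooth and the solution of $\Delta\phi=\beta$,
$\phi|_{\partial\Omega}=0$, has a unique and non-degenerate minimum. The upper
bound in Theorem~\ref{thm:const}(1) improves, for simply connected domains,
Lieb's inequality $\lambda(b)\leq\lambda(0)+b$ (see~\cite{ahs}).

Erd\H{o}s~\cite{er2} showed that the energy is in general not monotone in the
field. Comparison theorems in the whole plane can be found
in~\cite{er2,loth,lrw}. For the Neumann condition and a constant field,
monotonicity is due to Fournais and Helffer~\cite{fohe} for large $b$, and to
L\'ena and Sundqvist~\cite{lesu} for all $b$ in the disc. The lowest Neumann
eigenvalue does not satisfy~\eqref{eq:hyp}, and we do not settle its
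monotonicity at all field strengths in general domains.
\end{remark}

The counterexample of~\cite{fope2} in the whole plane uses a field with zeros.
It is asked there whether a strictly positive field can also break strong
diamagnetism for large field strengths, and this is ruled out for radial fields
with a non-degenerate minimum on a circle. Condition~\eqref{eq:hyp} fails in
this setting, but the identity behind our proofs still gives the answer for
magnetic wells of arbitrary shape.

\begin{thm}\label{thm:plane}
Assume that $A$ grows at most polynomially and that
\[
0<b:=\inf_{\R^2}\beta<\liminf_{|x|\to+\infty}\beta(x).
\]
Let $\Lambda(\sigma)$ be the bottom of the spectrum of $(-i\nabla-\sigma A)^2$
in $L^2(\R^2)$. Then
\[
\frac{\Lambda(\tau)-\Lambda(\sigma)}{\tau-\sigma}\to b
\quad\text{as }\sigma,\tau\to+\infty,\ \sigma\neq\tau.
\]
In particular, $\Lambda$ is strictly increasing on a half-line.
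\end{thm}

Section~\ref{sec:aux} contains a priori estimates for eigenfunctions without
zeros. A continuity argument turns them into a proof of Theorem~\ref{thm:main},
for the Robin condition in Section~\ref{sec:robin} and for the Dirichlet
condition in Section~\ref{sec:dirichlet}. Theorems~\ref{thm:const}
and~\ref{thm:pauli} are deduced in Section~\ref{sec:cons}, and
Theorem~\ref{thm:plane} is proved in Section~\ref{sec:plane}.

\section{Auxiliary results}\label{sec:aux}

\subsection{Introduction}
Throughout this section $\Omega$ is smooth and simply connected, and
$u\in C^\infty(\overline\Omega)$ satisfies~\eqref{eq:robin} and
\begin{equation}\label{eq:eq}
(-i\nabla-A)^2u=Wu,
\end{equation}
with $A$ and $W$ real and smooth on $\overline\Omega$. We assume that, for some
$0\leq\kappa<1$,
\begin{equation}\label{eq:standing}
W>0,\qquad |\beta|\leq\kappa W,\qquad u\neq0
\qquad\text{everywhere in }\overline\Omega.
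\end{equation}
The density and the current of $u$ are
\[
\rho=|u|^2,\qquad j=\im\bigl(\bar u(\nabla-iA)u\bigr).
\]
By~\eqref{eq:eq} and~\eqref{eq:robin} we have $\Div j=0$ in $\Omega$ and
$\nu\cdot j=0$ on $\partial\Omega$. Since $\Omega$ is simply connected, and so
has a connected boundary, there is a $\psi\in C^\infty(\overline\Omega)$ with
\[
j=\nabla^\perp\psi,\qquad \psi|_{\partial\Omega}=0.
\]
We put
\[
\theta=\frac{2\psi}{\rho},\qquad p_\pm=\frac\rho2\pm\psi .
\]

Dividing by a reference state and integrating by parts against a stream
function is a known technique in Ginzburg--Landau and Gross--Pitaevskii theory,
see~\cite{lami,ajr,coro}. In~\cite{ajr,coro} the stream function is compared
with the density for a profile depending on one variable. The new ingredients
here are Lemmas~\ref{lem:upper} and~\ref{lem:lower}, which require no symmetry.

\begin{lemma}\label{lem:system}
In $\Omega$ we have
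\begin{equation}\label{eq:psi}
-\Div\Bigl(\frac{\nabla\psi}{\rho}\Bigr)=\beta
\end{equation}
and
\begin{equation}\label{eq:p}
\Delta p_\pm=\frac{|\nabla p_\pm|^2}{\rho}-(W\pm\beta)\rho .
\end{equation}
At every critical point of $\theta$,
\begin{equation}\label{eq:crit}
\Delta\theta=\theta(1-\theta^2)\frac{|\nabla\rho|^2}{2\rho^2}+2(W\theta-\beta).
\end{equation}
\end{lemma}

\begin{proof}
Locally $u=\sqrt\rho\,e^{i\phi}$, so that
$\nabla^\perp\psi/\rho=\nabla\phi-A$. Taking the curl gives~\eqref{eq:psi},
that is,
\begin{equation}\label{eq:lappsi}
\Delta\psi=\frac{\nabla\rho\cdot\nabla\psi}{\rho}-\beta\rho .
\end{equation}
From~\eqref{eq:eq} we get
\begin{equation}\label{eq:laprho}
\frac12\Delta\rho=|(\nabla-iA)u|^2-W\rho
=\frac{|\nabla\rho|^2}{4\rho}+\frac{|\nabla\psi|^2}{\rho}-W\rho .
\end{equation}
The sum and the difference of these equations give~\eqref{eq:p}. Where
$\nabla\theta=0$ we have $2\nabla\psi=\theta\nabla\rho$ and
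$\rho\Delta\theta=2\Delta\psi-\theta\Delta\rho$. Inserting~\eqref{eq:lappsi}
and~\eqref{eq:laprho} gives~\eqref{eq:crit}.
\end{proof}

\subsection{Upper bound on the stream function}

\begin{lemma}\label{lem:upper}
We have $|\theta|\leq\kappa$ in $\overline\Omega$. If $\beta\geq0$, then
$\theta\geq0$.
\end{lemma}

\begin{proof}
Since $W\pm\beta>0$, equation~\eqref{eq:p} shows that $\Delta p_\pm<0$ at every
critical point of $p_\pm$. The minimum of $p_\pm$ is therefore attained on
$\partial\Omega$, where $p_\pm=\rho/2>0$. Thus $p_\pm>0$, which means that
$|\theta|<1$.

The function $\theta$ vanishes on $\partial\Omega$. If its maximum were larger
than $\kappa$, it would be attained at an interior point with
$\kappa<\theta<1$. At that point~\eqref{eq:crit} gives $\Delta\theta>0$, which
is impossible. The same argument excludes a minimum below $-\kappa$ and, if
$\beta\geq0$, a negative minimum.
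\end{proof}

\subsection{Lower bound on the modulus}
The modulus of $u$ need not be superharmonic, but it is comparable to a
function that is.

\begin{lemma}\label{lem:lower}
The function $F=|u|\sqrt{1-\theta^2}$ is superharmonic in $\Omega$. For every
closed disc $K\subset\Omega$ with center $x$,
\begin{equation}\label{eq:mean}
|u(x)|\geq\frac{\sqrt{1-\kappa^2}}{|K|}\int_K|u|\,dy .
\end{equation}
If $\Omega$ is the unit disc $\D$, then also
\begin{equation}\label{eq:hopf}
|u(x)|\geq\sqrt{1-\kappa^2}\,(1-|x|)\min_{|y|=1/2}|u(y)|
\quad\text{for }\tfrac12\leq|x|\leq1 .
\end{equation}
\end{lemma}

\begin{proof}
We have $F=2(p_+^{-1}+p_-^{-1})^{-1/2}$. Let $s_\pm=p_\mp/\rho$, so that
$s_\pm>0$ and $s_++s_-=1$, and let $X_\pm=\nabla p_\pm/p_\pm$. As a function of
$(p_+,p_-)$, $F$ satisfies
\[
\frac{\partial F}{\partial p_\pm}=\frac{Fs_\pm}{2p_\pm},\qquad
\frac{\partial^2F}{\partial p_\pm^2}
=\frac{F}{p_\pm^2}\Bigl(\frac34s_\pm^2-s_\pm\Bigr),\qquad
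\frac{\partial^2F}{\partial p_+\partial p_-}=\frac{3Fs_+s_-}{4p_+p_-}.
\]
We compute $\Delta F/F$ by the chain rule and~\eqref{eq:p}. The coefficient of
$X_+\cdot X_-$ is $\frac32s_+s_-$, and that of $|X_\pm|^2$ is
\[
\tfrac34s_\pm^2-s_\pm+\tfrac12s_+s_-=-\tfrac14s_\pm^2-\tfrac12s_+s_- .
\]
These terms form two squares, and we obtain
\[
\begin{aligned}
-\frac{\Delta F}{F}
&=\frac14|s_+X_+-s_-X_-|^2+\frac{s_+s_-}{2}|X_+-X_-|^2\\
&\quad+\frac{p_-}{2p_+}(W+\beta)+\frac{p_+}{2p_-}(W-\beta)>0 .
\end{aligned}
\]
By Lemma~\ref{lem:upper}, $\sqrt{1-\kappa^2}\,|u|\leq F\leq|u|$.
Hence~\eqref{eq:mean} follows from the mean value inequality for $F$. In the
annulus $\frac12\leq|x|\leq1$ the minimum principle gives
\[
F(x)\geq\frac{\log(1/|x|)}{\log2}\min_{|y|=1/2}F(y),
\]
and this implies~\eqref{eq:hopf}.
\end{proof}

\subsection{A ground state representation}
Let $a$ be a smooth real vector field, and define
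\[
\q_a[v]=\int_\Omega\bigl(|(\nabla-iA-ia)v|^2-W|v|^2\bigr)\,dx
+\int_{\partial\Omega}\gamma|v|^2\,ds .
\]

\begin{lemma}\label{lem:gsr}
For all $v\in H^1(\Omega)$,
\begin{equation}\label{eq:gsr}
\q_a[v]\geq(1-\kappa)\int_\Omega\rho\,\Bigl|(\nabla-ia)\frac vu\Bigr|^2dx
+\int_\Omega\theta\,(\curl a)|v|^2\,dx .
\end{equation}
In particular, $\q_0$ is non-negative and vanishes only on the multiples of $u$.
\end{lemma}

\begin{proof}
By density we may take $v=gu$ with $g$ smooth. Let $D=\nabla-ia$ and
$Z=\im(\bar gDg)$. Then
\[
|(\nabla-iA-ia)v|^2=\rho|Dg|^2+2j\cdot Z
+|g|^2|(\nabla-iA)u|^2+\tfrac12\nabla|g|^2\cdot\nabla\rho .
\]
We test~\eqref{eq:eq} against $|g|^2u$ and take the real part. This shows that
the integral of the last two terms cancels the terms with $W$ and $\gamma$ in
$\q_a[v]$. Thus
\begin{equation}\label{eq:identity}
\q_a[gu]=\int_\Omega\bigl(\rho|Dg|^2+2j\cdot Z\bigr)\,dx .
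\end{equation}
Since $\psi$ vanishes on the boundary,
$2\int j\cdot Z\,dx=-\int\theta\rho\curl Z\,dx$. Finally,
\begin{equation}\label{eq:curl}
\curl Z=2\im\bigl(\overline{D_1g}\,D_2g\bigr)-(\curl a)|g|^2 .
\end{equation}
The first term on the right is at most $|Dg|^2$ in absolute value,
so~\eqref{eq:gsr} follows from Lemma~\ref{lem:upper}.
\end{proof}

\section{Proof of Theorem~\ref{thm:main} for the Robin condition}
\label{sec:robin}

It suffices to find one ground state without zeros in $\overline\Omega$.
Lemmas~\ref{lem:upper} and~\ref{lem:gsr}, with $W=\lambda-V$, then give all the
assertions. We obtain it by deforming the problem into a non-magnetic one.

Fix $E$ with $\sup_\Omega(V+|\beta|)<E<\lambda$, and put
$\kappa_0=\sup_\Omega|\beta|/(E-V)<1$. Let $\Phi\colon\D\to\Omega$ be a
conformal bijection. By the Kellogg--Warschawski theorem it extends to a smooth
diffeomorphism of the closures. For $0\leq r\leq1$ let
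\[
\Phi_r(z)=\Phi(rz),\qquad \omega_r(z)=|\Phi'(rz)|^2,\qquad A_r=\Phi_r^*A,
\]
where $A$ is pulled back as a one-form. Then $A_0=0$ and
$\curl A_r=r^2\omega_r\,\beta\circ\Phi_r$. For a smooth real function $\eta$ on
$\partial\D$, let $\mu(r,\eta)$ be the lowest eigenvalue, in
$L^2(\D,\omega_r\,dx)$, of the form
\begin{equation}\label{eq:family}
\int_\D\bigl(|(\nabla-iA_r)v|^2+r^2\omega_r(V\circ\Phi_r-E)|v|^2\bigr)\,dx
+\int_{\partial\D}\eta|v|^2\,ds
\end{equation}
on $H^1(\D)$. For $r=1$ and $\eta=\eta_1:=|\Phi'|\,\gamma\circ\Phi$, this is
the form of $\Ham-E$ in conformal coordinates. Thus
$\mu(1,\eta_1)=\lambda-E>0$.

\begin{lemma}\label{lem:path}
There is a constant $N>\max|\eta_1|$ such that $\mu>0$ along the path $\Gamma$
formed by
\[
(r,N),\quad 0\leq r\leq1,\qquad\text{followed by}\qquad
\bigl(1,(1-s)N+s\eta_1\bigr),\quad 0\leq s\leq1 .
\]
\end{lemma}

\begin{proof}
As $N\to+\infty$, $\mu(r,N)$ increases to the lowest Dirichlet eigenvalue
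of~\eqref{eq:family}. This limit is positive for $r=0$. For $r>0$ it equals
$r^2(\lambda_r-E)$, where $\lambda_r\geq\lambda$ is the lowest Dirichlet
eigenvalue of $\Ham$ in $\Phi(r\D)$, so it is again positive. The relatively
open sets $\{r:\mu(r,N)>0\}$ therefore increase with $N$ and cover $[0,1]$. By
compactness they equal $[0,1]$ for large $N$. On the second part of $\Gamma$ we
have $\eta\geq\eta_1$, and so $\mu\geq\mu(1,\eta_1)>0$.
\end{proof}

At each point of $\Gamma$, a ground state of~\eqref{eq:family} satisfies a
Robin condition and the equation $(-i\nabla-A_r)^2u=Wu$, with
\[
W=\omega_r\bigl(\mu+r^2(E-V\circ\Phi_r)\bigr)>0,\qquad
|\curl A_r|\leq\kappa_0W .
\]
If it has no zero in $\overline\D$, the results of Section~\ref{sec:aux} apply
to it with $\kappa=\kappa_0$.

\begin{lemma}\label{lem:continuity}
At every point of $\Gamma$ the form~\eqref{eq:family} has a ground state
without zeros in $\overline\D$.
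\end{lemma}

\begin{proof}
Let $S\subset\Gamma$ be the set of points where this holds. It contains
$(0,N)$, where the problem is that of the Robin Laplacian in the disc.

The coefficients of~\eqref{eq:family} vary continuously in $C^\infty$ along
$\Gamma$, and $\mu$ is continuous. Suppose that $t_n\to t$ in $\Gamma$ and that
$u_n$ is a normalized ground state at $t_n$. By elliptic regularity, a
subsequence of $(u_n)$ converges in $C^1(\overline\D)$ to a normalized ground
state $u$ at $t$.

\emph{The set $S$ is open.} If $t\in S$, then the eigenvalue at $t$ is simple
by Lemma~\ref{lem:gsr}. Hence $u$ has no zero in $\overline\D$, and the same
holds for $u_n$ far out in the subsequence. So $t$ is not a limit of points
outside $S$.

\emph{The set $S$ is closed.} Let $t_n\in S$, and choose $u_n$ without zeros.
The inequalities~\eqref{eq:mean} and~\eqref{eq:hopf} hold for $u_n$ with
$\kappa=\kappa_0$, and they pass to the limit $u$. By~\eqref{eq:mean} the zero
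set of $u$ in $\D$ is open. It is also relatively closed and $u\not\equiv0$, so
it is empty. Suppose that $u(x_0)=0$ with $|x_0|=1$. The Robin condition gives
$\partial_\nu u(x_0)=0$, whence $u(sx_0)=o(1-s)$ as $s\nearrow1$. This
contradicts~\eqref{eq:hopf}. Thus $t\in S$.

Since $\Gamma$ is connected, $S=\Gamma$.
\end{proof}

At the endpoint $(1,\eta_1)$, Lemma~\ref{lem:continuity} provides the required
ground state of $\Ham$.

\section{Proof of Theorem~\ref{thm:main} for the Dirichlet condition}
\label{sec:dirichlet}

Let $\Phi\colon\D\to\Omega$ again be conformal. The domains
$\Omega_r=\Phi(r\D)$, $0<r<1$, are smooth and simply connected, and they
exhaust $\Omega$.

\begin{lemma}\label{lem:limit}
There are a ground state $u$ without zeros in $\Omega$ and a function $\theta$
with the properties stated in Theorem~\ref{thm:main}.
\end{lemma}

\begin{proof}
Fix $r$, and consider normalized ground states in $\Omega_r$ with a constant
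Robin coefficient $N\to+\infty$. They are bounded in $H^1(\Omega_r)$ and their
traces tend to zero. Thus the eigenvalues converge to the lowest Dirichlet
eigenvalue $\lambda_r$ in $\Omega_r$, and a subsequence of the ground states
converges in $L^2$ to a Dirichlet ground state.

Next, $\lambda_r\to\lambda$ as $r\to1$. The Dirichlet ground states in
$\Omega_r$, extended by zero, stay bounded in $H^1_0(\Omega)$. A sequence of
them therefore converges in $L^2$ to a normalized ground state $u$ in $\Omega$.

A diagonal choice gives $r_n\to1$ and Robin ground states $u_n$ in
$\Omega_{r_n}$ such that $u_n\to u$ in $L^2_{\rm loc}(\Omega)$ and the
eigenvalues tend to $\lambda$. By interior regularity, $u_n\to u$ in
$C^\infty_{\rm loc}(\Omega)$. For large $n$ the Robin problems
satisfy~\eqref{eq:hyp}. By Section~\ref{sec:robin}, $u_n$ then
satisfies~\eqref{eq:standing}, with constants $\kappa_n$ such that
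$\limsup\kappa_n\leq\kappa$. Hence~\eqref{eq:mean} holds for $u$, and as before
it follows that $u$ has no zero.

The stream functions satisfy $2|\psi_n|\leq\kappa_n|u_n|^2$, and their
gradients converge in $C^\infty_{\rm loc}$. A subsequence thus converges to a
smooth function $\psi$, and $\theta=2\psi/|u|^2$ satisfies~\eqref{eq:theta}. If
$\beta\geq0$, then $\psi_n\geq0$ and so $\theta\geq0$.
\end{proof}

The identities of Lemma~\ref{lem:system} are local, so they hold for this $u$,
with $W=\lambda-V$.

\begin{lemma}\label{lem:compare}
Let $u$ and $\theta$ be as in Lemma~\ref{lem:limit}. Let $\tilde A=A+a$ be
another smooth vector potential, with field $\tilde\beta$. For all
$v\in H^1_0(\Omega)$,
\begin{multline}\label{eq:compare}
\int_\Omega\bigl(|(\nabla-i\tilde A)v|^2+V|v|^2\bigr)\,dx\\
\geq\int_\Omega\bigl(\lambda+\theta(\tilde\beta-\beta)\bigr)|v|^2\,dx
+(1-\kappa)\int_\Omega\rho\,\Bigl|(\nabla-ia)\frac vu\Bigr|^2dx .
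\end{multline}
\end{lemma}

\begin{proof}
For $v\in C_0^\infty(\Omega)$ the proof of Lemma~\ref{lem:gsr} applies, with no
boundary terms. The general case follows by density: we first restrict the last
integral to $\Omega_r$, and then let $r\to1$.
\end{proof}

If $v$ is any ground state, \eqref{eq:compare} with $a=0$ shows that $v/u$ is
constant. This finishes the proof of Theorem~\ref{thm:main}.

\section{Proof of Theorems~\ref{thm:const} and~\ref{thm:pauli}}
\label{sec:cons}

Put $\Pi=-i\nabla-A$, $\Pi_\pm=\Pi_1\pm i\Pi_2$ and
$\partial_\pm=\partial_1\pm i\partial_2$. We recall the standard identities
\begin{equation}\label{eq:ladder}
\Pi_\pm\Pi_\mp=\Pi^2\pm\beta,\qquad
\|\Pi v\|^2=\|\Pi_+v\|^2+\int\beta|v|^2\,dx ,
\end{equation}
the second one for $v\in H^1_0(\Omega)$. For such $v$, $\Pi_+v=0$ implies
$v=0$. Indeed, let $h$ solve $\partial_+h=i(A_1+iA_2)$ in a disc containing
$\overline\Omega$. Then $e^{-h}v$, extended by zero, is holomorphic with compact
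support. Consequently
\begin{equation}\label{eq:strict}
\lambda_P(\beta)>0\quad\text{for every }\beta,
\qquad\text{and in particular}\quad \lambda(b)>b .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:const}]
(1) By~\eqref{eq:strict}, Theorem~\ref{thm:main} applies with $V=0$ and
$\kappa=b/\lambda(b)$. Thus $\lambda(b)$ is simple, the normalized ground state
$u_b$ has no zero, and $0\leq\theta\leq\kappa$. In the gauge
$A=\frac b2(-x_2,x_1)$, analytic perturbation theory shows that $\lambda(b)$ is
analytic and that $u_b$ can be chosen continuously in $L^2$. Taking $v=u_{c}$
in~\eqref{eq:compare} we get
\[
\lambda(c)-\lambda(b)\geq(c-b)\int_\Omega\theta|u_c|^2\,dx .
\]
We divide by $c-b$ and let $c\to b$ from both sides. This gives
\[
\lambda'(b)=\int_\Omega\theta|u_b|^2\,dx\in[0,\kappa].
\]
By~\eqref{eq:psi}, $\theta\not\equiv0$. If $\theta\equiv\kappa$,
then~\eqref{eq:crit} gives $\nabla\rho\equiv0$, which is impossible for a
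non-zero element of $H^1_0(\Omega)$. This proves~\eqref{eq:deriv}. In
particular $\lambda(b)^2-b^2$ is strictly decreasing, which gives the stated
upper bound.

(2) We keep $u=u_b$, with its $\rho$, $\psi$ and $\theta$, and let $\tilde A$ be
a vector potential of the variable field $\beta$. If $\beta\geq b$, the claim
follows from~\eqref{eq:compare} since $\theta\geq0$.

Assume that $|\beta|\leq b$. Let $f\in H^1(\Omega)$ have compact support in some
$\Omega_r$ and satisfy $0\leq f\leq|u|$. Let $\chi$ solve
\[
-\Div(\nabla\chi/\rho)=\beta\quad\text{in }\Omega_r,\qquad
\chi=0\quad\text{on }\partial\Omega_r .
\]
Using~\eqref{eq:psi} for the constant field we find that
\[
\int_{\Omega_r}\frac{|\nabla\chi|^2}{\rho}\,dx
=\int_{\Omega_r}\beta\chi\,dx
\leq\int_{\Omega_r}b|\chi|\,dx
=\int_{\Omega_r}\frac{\nabla\psi\cdot\nabla|\chi|}{\rho}\,dx .
\]
By the Cauchy--Schwarz inequality the left-hand side is at most
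$\int_\Omega|\nabla\psi|^2/\rho\,dx$. The vector field
$\tilde A+\nabla^\perp\chi/\rho$ has zero curl, so it is a gradient $\nabla\phi$
in $\Omega_r$. The trial state $fe^{i\phi}$ gives
\[
\lambda(\beta)\|f\|^2
\leq\int_{\Omega_r}\Bigl(|\nabla f|^2+f^2\frac{|\nabla\chi|^2}{\rho^2}\Bigr)dx
\leq\int_\Omega\Bigl(|\nabla f|^2+\frac{|\nabla\psi|^2}{\rho}\Bigr)dx .
\]
We choose $f=\min(|u|,|v_n|)$, where $v_n\in C_0^\infty(\Omega)$ tends to $u$ in
$H^1$. Then $f\to|u|$ in $H^1$, and the right-hand side tends to $\lambda(b)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pauli}]
With $V=-\beta$ we have $V+|\beta|=0$ in $\Omega$, so~\eqref{eq:hyp} follows
from~\eqref{eq:strict}. This gives the first statement. Let $v$ be a normalized
eigenfunction for $\lambda_P(\tilde\beta)$. By~\eqref{eq:compare},
\[
\lambda_P(\tilde\beta)\geq\lambda_P(\beta)
+\int_\Omega(1-\theta)(\beta-\tilde\beta)|v|^2\,dx .
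\]
The integral is positive, since $\theta<1$ and since, by unique continuation,
$v$ does not vanish on any open set.
\end{proof}

\begin{remark}\label{rem:sharp}
We verify that Theorem~\ref{thm:main} is sharp, using the Dirichlet condition
and the gauge $A=\frac b2(-x_2,x_1)$. In a continuous family of rotation
invariant problems with a simple lowest eigenvalue, the angular momentum of the
ground state is constant.

Consider first the annulus $1<|x|<2$ with $V=0$, where $\lambda(b)>b$ still
holds. If $\lambda(b)$ were simple for all $b\geq0$, the ground state would stay
radial, and so $\lambda(b)\geq b^2/4$. But comparison with a disc inside the
annulus gives $\lambda(b)\leq b+C$.

Next, take the disc $|x|<R$, the field $b=1$ and $V=s\chi$. Here
$0\leq s\leq\epsilon$, and $\chi\in C_0^\infty(\R^2)$ is radial with
$0\leq\chi\leq1$ and $\chi\not\equiv0$. Then
$\lambda>1\geq\sup(V+|\beta|)-\epsilon$. For $s=0$ the ground state is radial,
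being simple and free of zeros. For $s=\epsilon$ the energy of radial functions
is at least the lowest eigenvalue of $-\Delta+|x|^2/4+\epsilon\chi$ in $\R^2$,
which is larger than $1$. On the other hand, a Gaussian trial state far from
the support of $\chi$ shows that $\lambda\to1$ as $R\to+\infty$. Thus, for
large $R$, $\lambda$ is degenerate for some $s\in(0,\epsilon]$.
\end{remark}

\section{Proof of Theorem~\ref{thm:plane}}\label{sec:plane}

In this section $\Pi=-i\nabla-\sigma A$, integrals are over $\R^2$, and limits
are taken as $\sigma\to+\infty$. The identities~\eqref{eq:ladder} hold with
$\sigma\beta$ in place of $\beta$, the second one on the whole form domain.
They give $\Lambda\geq\sigma b$, and the lower bound
$\sigma\liminf_{|x|\to+\infty}\beta$ for the essential spectrum. A Gaussian
trial state at a minimum point of $\beta$ gives $\Lambda=\sigma b+o(\sigma)$.

For large $\sigma$ there is thus a normalized ground state $u$, possibly not
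unique. We put $\rho=|u|^2$ and $j=\im(\bar u(\nabla-i\sigma A)u)$. Then
$\Div j=0$, $\|j\|_{L^1}\leq\sqrt\Lambda$, and
\begin{equation}\label{eq:small}
\|\Pi_+u\|^2+\sigma\int(\beta-b)\rho\,dx=\Lambda-\sigma b=o(\sigma).
\end{equation}
The calculation in~\eqref{eq:curl} shows that
$|\Pi_-u|^2=|\Pi_+u|^2+2\sigma\beta\rho+2\curl j$. Hence, for fixed
$\chi\in C_0^\infty(\R^2)$,
\begin{equation}\label{eq:minus}
\int\chi|\Pi_-u|^2\,dx=2\sigma b\int\chi\rho\,dx+o(\sigma).
\end{equation}

\begin{lemma}\label{lem:response}
For every fixed real vector field $Z\in C_0^\infty(\R^2)$,
\begin{equation}\label{eq:response}
-2\int j\cdot Z\,dx=\int\rho\curl Z\,dx+o(1).
\end{equation}
\end{lemma}

\begin{proof}
Let $\q[v]=\|\Pi v\|^2-\Lambda\|v\|^2\geq0$. Fix a complex valued
$g\in C_0^\infty(\R^2)$. We use the trial state $gu+w$, where
\[
w=\frac{i}{2\sigma b}(\partial_+g)\,\Pi_-u
\]
is modeled on the usual guiding center correction. Note that
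$\|w\|=O(\sigma^{-1/2})$.

Since $\Pi_+\Pi_-u=(\Lambda+\sigma\beta)u$, it follows from~\eqref{eq:small}
that $\Pi_+w=i(\partial_+g)u+o(1)$ in $L^2$. By~\eqref{eq:small}
and~\eqref{eq:minus}, $\sigma\int(\beta-b)|w|^2\,dx=o(1)$. Thus,
by~\eqref{eq:ladder} and $\Lambda\geq\sigma b$,
\[
\q[w]\leq\int|\partial_+g|^2\rho\,dx+o(1).
\]
For the cross term we use
\[
(\Pi^2-\Lambda)(gu)
=-i(\partial_+g)\Pi_-u-i(\partial_-g)\Pi_+u-(\Delta g)u .
\]
Together with~\eqref{eq:small} and~\eqref{eq:minus} this gives
\[
\int\bar w\,(\Pi^2-\Lambda)(gu)\,dx=-\int|\partial_+g|^2\rho\,dx+o(1).
\]
Let $Z=\im(\bar g\nabla g)$. The identity~\eqref{eq:identity}, whose proof does
not use that $u\neq0$, reads $\q[gu]=\int(\rho|\nabla g|^2+2j\cdot Z)\,dx$.
Moreover, $|\partial_+g|^2=|\nabla g|^2-\curl Z$. Adding up, we obtain
\[
0\leq\q[gu+w]\leq\int\bigl(2j\cdot Z+\rho\curl Z\bigr)\,dx+o(1).
\]
Replacing $g$ by $\bar g$ changes the sign of $Z$, so~\eqref{eq:response} holds
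for this $Z$.

If $g=g_1+ig_2$, then $Z=2g_1\nabla g_2-\nabla(g_1g_2)$, and gradients
contribute to neither integral in~\eqref{eq:response}. The lemma is therefore
true for $Z=g_1\nabla g_2$. Choosing $g_2=x_1$ or $g_2=x_2$ near the support of
$g_1$, and adding, we get the general case.
\end{proof}

To control the tails we use an Agmon estimate. Choose $\delta,R>0$ such that
$\beta\geq b+3\delta$ for $|x|\geq R$, and let
$\phi=\sqrt{\delta\sigma}\min\bigl((|x|-R)_+,N\bigr)$. Then
\[
\sigma\int\beta e^{2\phi}\rho\,dx\leq\|\Pi(e^\phi u)\|^2
=\int\bigl(\Lambda+|\nabla\phi|^2\bigr)e^{2\phi}\rho\,dx .
\]
Once $\Lambda\leq\sigma(b+\delta)$, this implies
$\int_{|x|\geq R}e^{2\phi}\rho\,dx\leq1$, and we may let $N\to+\infty$. Since
$A$ grows at most polynomially, $\int_{|x|\geq R+1}(1+|A|^2)\rho\,dx$ decays
faster than any power of $\sigma$. In particular $\|Au\|^2\leq C$, with $C$
independent of large $\sigma$.

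We apply Lemma~\ref{lem:response} to $Z=\chi A$, where
$\chi\in C_0^\infty(\R^2)$ equals $1$ for $|x|\leq R+1$. With~\eqref{eq:small}
we find that
\[
M(\sigma):=-2\int j\cdot A\,dx=b+o(1).
\]
Using $u$ as a trial state at field strength $\tau$ gives
\[
\Lambda(\tau)\leq\Lambda(\sigma)+M(\sigma)(\tau-\sigma)+C(\tau-\sigma)^2 .
\]
The same holds with $\sigma$ and $\tau$ interchanged. Hence, for large
$\sigma<\tau$,
\[
M(\tau)-C(\tau-\sigma)\leq\frac{\Lambda(\tau)-\Lambda(\sigma)}{\tau-\sigma}
\leq M(\sigma)+C(\tau-\sigma).
\]
We sum over a partition of $[\sigma,\tau]$ and let its mesh tend to zero. This
shows that the difference quotient lies between the infimum and the supremum of
$M$ over $[\sigma,\tau]$. Both tend to $b$, and Theorem~\ref{thm:plane}
follows.

\end{document}
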